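\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Glie}{\mathfrak{g}}
\newcommand{\Kt}{\mathfrak{K}_t}
\newcommand{\Yim}{\mathcal{Y}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\demo}{\noindent{\it\small Proof:}\quad}

\newtheorem{defi}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\title[Theta functions and $t$-screening operators]{Theta functions and positive bases in the kernel of the $t$-screening operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quantum theta functions form the smallest positive basis of a skew-symmetric quantum cluster algebra. Precisely, every bar-invariant pointed basis which has positive structure constants and contains the monomials of two opposite clusters expands positively in theta functions. For any simple Lie algebra, we deduce that the common kernel of the $t$-screening operators has a basis of theta functions, and that the simple $q,t$-characters are positive in this basis. The coefficients are stable tensor product multiplicities. The same positivity holds for the dual canonical bases of quantum unipotent subgroups in all symmetric Kac--Moody types.
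\end{abstract}

\maketitle

\section{Introduction}

We fix a simple Lie algebra $\Glie$ and a parameter $q\in\CC^*$ of infinite order.

For $\U_q(\Glie)$, characters can be read from the tensor product rule. If $\mu$ is far from the walls of the dominant chamber, then
$$V(\lambda)\otimes V(\mu)\simeq\bigoplus_\nu V(\mu+\nu)^{\oplus\dim V(\lambda)_\nu}.$$

For the quantum affine algebra $\U_q(\hat\Glie)$, characters are replaced by the $q$-characters $\chi_q$ of Frenkel and Reshetikhin. These span the common kernel of the screening operators \cite{FR}, \cite{FM}. Nakajima \cite{Nak} and Varagnolo--Vasserot \cite{VV} deformed this ring in the $ADE$ case. Hernandez \cite{H1}, \cite{H2} defined $t$-screening operators $S_{i,t}$ in all types, and their common kernel
$$\Kt=\bigcap_{i\in I}\operatorname{Ker}(S_{i,t})$$
is the quantum Grothendieck ring. It has a canonical basis of simple $q,t$-characters $L_t(m)$, indexed by the dominant monomials and defined by a Kazhdan--Lusztig recursion. Its structure constants are positive \cite{VV}, \cite{FHOO1}.

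The screening equations alone do not single out the simple characters. The algorithm of \cite{FM} looks for a smallest solution with a given highest monomial, and it does not always return $\chi_q(L(m))$. So it is natural to ask whether $\Kt$ has a smallest positive basis, and how the simple characters are built from it.

There is a candidate. The ring $\Kt$ is governed by quantum cluster algebras \cite{HL1}, \cite{HL2}, \cite{FHOO2}, and these carry the theta functions $\vartheta_m$ of Gross--Hacking--Keel--Kontsevich \cite{GHKK}, quantized by Davison--Mandel \cite{DM}. Their coefficients count broken lines, and their structure constants are positive. The canonical basis and the theta basis share the cluster monomials, but they differ in general. For the Kronecker quiver, for instance, they involve the Chebyshev polynomials of the second and of the first kind respectively. The comparison of the two bases in rank two was raised, in terms of greedy bases, in \cite{LLRZ}. The known positivity of canonical bases in every cluster does not settle it. Indeed, in wild rank two some elements are positive in every cluster but are not positive combinations of theta functions \cite{LLZ}, \cite{haiku}.

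In this article we prove that the theta functions form the smallest positive basis, for every skew-symmetric exchange matrix. The closest earlier results known to us are of two kinds. Mandel \cite{Man} and Davison--Mandel \cite{DM} showed that an element is a positive combination of theta functions as soon as it is positive at every generic point of the scattering diagram. L\^e--Thurston--Yu \cite{LTY} obtained a lower bound for those positive bases of skein algebras which are defined by a sequence of polynomials.

Section 2 contains the background. In section 3 we define positive bases $(P_m)$. In section 4 we show that they all have the same asymptotic behaviour. In section 5 we deduce an analog of the tensor product rule above, and then the minimality property (theorem \ref{minimal}):
$$P_m\in\vartheta_m+\sum_{m'<m}R_+\,\vartheta_{m'},$$
where $R_+$ denotes the Laurent polynomials with coefficients in $\NN$. In section 6 we return to the screening operators and obtain, for every $\Glie$ (theorem \ref{kernel}):
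$$\Kt=\bigoplus_{m\text{ dominant}}\ZZ[t^{\pm1/2}]\,\vartheta_m,\qquad
L_t(m)\in\vartheta_m+\sum_{m'<m}\NN[t^{\pm1}]\,\vartheta_{m'}.$$
Up to a power of $t$, the coefficient of $\vartheta_{m'}$ is the multiplicity of $L_t(m'h)$ in $L_t(m)*L_t(h)$ for a suitable large $h$. Section 7 treats dual canonical bases.

Hernandez and Leclerc \cite{HL1} obtained positivity in a cluster by multiplying with a large monomial of that cluster. In the wild regions of the scattering diagram there is no cluster. The point of our proof is that a basis element of large generic degree nevertheless behaves there as a monomial, to any given order. Its first correction term is shown to be non-positive by multiplying with two opposite cluster variables, a pair which we borrow from Qin's theory of triangular bases \cite{Qin}. A non-zero correction would then spread from chamber to chamber until it reached a cluster monomial, where there is none.

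\section{Background}

\subsection{Pointed series}

Fix an integer $e\geq1$. Put $R=\ZZ[t^{\pm1/e}]$ and $R_+=\NN[t^{\pm1/e}]$. For $a,b\in R$ we write $a\leq b$ if $b-a\in R_+$.

A \emph{datum} consists of a free abelian group $M$ of finite rank, written multiplicatively, a skew-symmetric bilinear form $\Lambda:M\times M\to\frac1e\ZZ$, and a finite family $(y_k)_{k\in S}$ of elements of $M$, such that
$$g:m\mapsto(\Lambda(y_k,m))_{k\in S}$$
maps $M$ onto $\ZZ^S$. The $y_k$ are then independent. For $v\in\NN^S$ we put $y^v=\prod_k y_k^{v_k}$, so that
\begin{equation}\label{pairing}
\Lambda(y^v,m)=v\cdot g(m),\qquad v\cdot g(y^v)=0.
\end{equation}
Vectors are compared coordinate by coordinate, and $(e_k)$ is the standard basis of $\ZZ^S$. We write $m'\leq m$ if $m'=my^v$ with $v\in\NN^S$.

For $m\in M$, let $\T_m$ be the space of formal series
$$f=\sum_{v\in\NN^S}f_v\,my^v,\qquad f_v\in\QQ(t^{1/e}).$$
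The rule $m*n=t^{\Lambda(m,n)}mn$ defines products $\T_m\times\T_n\to\T_{mn}$. The bar involution fixes the monomials and inverts $t^{1/e}$. It reverses products. We call $f$ \emph{pointed} if $f_0=1$. If a pointed series $P_n\in\T_n$ is given for every $n$, then each $f\in\T_m$ has a unique expansion $\sum_va_vP_{my^v}$, possibly infinite.

For $f,f'\in\T_m$ we write $f\equiv_vf'$ if $f_w=f'_w$ for all $w\leq v$. For $S'\subset S$, the restriction $f|_{S'}$ keeps the terms with $v\in\NN^{S'}$. Both notions are compatible with products.

A quantum seed \cite{BZ} with skew-symmetric exchange matrix and scalar symmetrizer gives a datum. Here $M$ is the group of Laurent monomials in the cluster variables $X_l$, the set $S$ indexes the mutable variables, and the exponent of $y_k$ is the $k$-th column of the exchange matrix. We normalize $t$ so that $\Lambda(y_k,X_l)=\delta_{k,l}$. Then $g(m)$ lists the exponents of the mutable variables in $m$.

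\subsection{Theta functions \cite{KS}, \cite{GHKK}, \cite{DM}}

Let $G\subset\T_1$ be the group of the series $\exp(\sum_{v\neq0}c_vy^v)$ with $\overline{c_v}=-c_v$. Its elements satisfy $\overline\Theta=\Theta^{-1}$. It contains the quantum dilogarithms
$$\EE(y_k)=\exp\Big(\sum_{j\geq1}\frac{(-1)^jy_k^j}{j(t^j-t^{-j})}\Big).$$
If $g_k(m)=-n\leq0$, then
\begin{equation}\label{binomial}
\EE(y_k)*m*\EE(y_k)^{-1}=\sum_{j=0}^n\begin{bmatrix}n\\j\end{bmatrix}_t my_k^j .
\end{equation}

A \emph{wall} is a cone of codimension one in $\RR^S$, contained in $u^\perp$ for a primitive $u\in\NN^S$, together with an element of $G$ which is a series in $y^u$. The \emph{quantum cluster scattering diagram} is the consistent family of walls, unique up to equivalence, whose incoming walls are the $(e_k^\perp,\EE(y_k))$. It is usually drawn in $M\otimes\RR$, and we project it by $g$.

A point $\theta\in\RR^S$ is \emph{generic} if it avoids a suitable countable family of hyperplanes, which includes all $u^\perp$ with $0\neq u\in\NN^S$. All points $\theta,\theta'$ below are generic. Let $\Theta_\theta\in G$ be the ordered product of the walls met along a path from the positive orthant to $\theta$. We normalize it so that $\Theta_\theta=\EE(y_k)$ when $S=\{k\}$ and $\theta<0$. The \emph{expansion of $f$ at $\theta$} is
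$$f^\theta=\Theta_\theta^{-1}*f*\Theta_\theta .$$

A \emph{broken line} with initial monomial $m$ and endpoint $\theta$ is a piecewise linear path $x:(-\infty,0]\to\RR^S$ with $x(0)=\theta$. Each linear piece has a label $c\,my^w$ and velocity $-g(my^w)$, and the first label is $m$. The label changes only on walls. On a wall in $u^\perp$, the vector $w$ increases by a positive multiple of $u$. We shall not need the rule giving the coefficients $c$.

The following facts are in \cite{DM}, after \cite{KS} and \cite{GHKK}. For the last one see also \cite{Mul}.

\begin{thm}\label{theta}\
\begin{enumerate}
\item We have $\Theta_\theta=1$ for $\theta$ in the positive orthant. If $y^w$ occurs in $\Theta_\theta^{-1}*\Theta_{\theta'}$, then $w$ is a sum of vectors $u\in\NN^S$ with $(\theta\cdot u)(\theta'\cdot u)<0$.
\item For $m\in M$ there is a bar-invariant pointed series $\vartheta_m\in\T_m$ such that $\vartheta_m^\theta$ is the sum of the final labels of the broken lines with initial monomial $m$ and endpoint $\theta$. The coefficients of $\vartheta_m^\theta$ lie in $\NN[t^{\pm1}]$. They depend only on $\theta$, on $g(m)$ and on the matrix $(\Lambda(y_k,y_l))$.
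\item The structure constants of the $\vartheta_m$ lie in $R_+$. If the datum comes from a quantum seed, every quantum cluster monomial is a theta function.
\item The series $\Theta_\theta$ and $\vartheta_m$ restrict to those of the datum $(M,\Lambda,(y_k)_{k\in S'})$, for any $S'\subset S$.
\end{enumerate}
\end{thm}

Part (1) is obtained by computing the ordered product along the segment $[\theta,\theta']$.

For $v\in\NN^S$, a \emph{$v$-chamber} is a connected component of the complement in $\RR^S$ of the hyperplanes $u^\perp$, where $0\neq u\in\NN^S$ and $u\leq v$. There are finitely many $v$-chambers, and each one meets $g(M)=\ZZ^S$. The next lemma is standard. Its last part is the argument of \cite{Man}.

\begin{lem}\label{basic}\
\begin{enumerate}
\item If $\theta,\theta'$ lie in the same $v$-chamber, then $f^\theta\equiv_vf^{\theta'}$. If $f$ is bar-invariant with coefficients in $R$, so is $f^\theta$.
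\item If $g(m)\geq0$ and $\theta\geq0$, or if $g(m)\leq0$ and $\theta\leq0$, then $\vartheta_m^\theta=m$.
\item Let $f=\sum_wa_w\vartheta_{my^w}$. If $g(my^v)$ lies in the closure of the $v$-chamber of $\theta$, then $(f^\theta)_v=a_v$.
\end{enumerate}
\end{lem}

\demo
(1) By theorem \ref{theta} (1) we have $\Theta_\theta\equiv_v\Theta_{\theta'}$. Bar-invariance is preserved because $\overline{\Theta_\theta}=\Theta_\theta^{-1}$. For the integrality, expand $f$ in theta functions and use theorem \ref{theta} (2).

(2) Along a broken line with current label $c\,my^w$, consider the function $x\cdot w$. It vanishes on the first piece. It is continuous at each bend, since there $w$ changes by a vector orthogonal to $x$. By \eqref{pairing} its derivative is $-w\cdot g(m)$. If $g(m)\geq0$, the final value of $w$ therefore satisfies $\theta\cdot w\leq0$. For $\theta\geq0$ this forces $w=0$. The other case is symmetric.

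(3) Consider a broken line ending at $\theta$, with initial monomial $my^w$ and final monomial $my^v$. It can bend only on hyperplanes $u^\perp$ with $u\leq v$. Its last piece lies on the ray $\theta+\RR_{\geq0}\,g(my^v)$, which stays in the $v$-chamber of $\theta$. So it does not bend, and $w=v$.
\qed

\subsection{The ring $\Kt$ \cite{H1}, \cite{H2}}\label{Kt}

We use the normalizations of \cite{FQ}, with $e=2$. Let $I$ be the set of nodes of $\Glie$ and $(d_i)$ the minimal symmetrizer. Choose $\epsilon:I\to\ZZ/2\ZZ$ with $\epsilon_i+\epsilon_j\equiv\min(d_i,d_j)$ for adjacent $i,j$. Put
$$\hat I=\{(i,p)\in I\times\ZZ\mid p\equiv\epsilon_i\},\qquad J=\{(i,s)\mid (i,s-d_i)\in\hat I\}.$$
We consider the monomials $m=\prod_{(i,p)\in\hat I}Y_{i,p}^{u_{i,p}(m)}$. Such a monomial is \emph{dominant} if all its exponents are non-negative. For $(i,s)\in J$ we put $y_{i,s}=A_{i,s}^{-1}$, where $A_{i,s}$ is the monomial of \cite{FR}. Thus $y_{i,s}$ is the product of $Y_{i,s-d_i}^{-1}Y_{i,s+d_i}^{-1}$ and of some $Y_{j,p}$ with $j\neq i$ and $|p-s|<d_i$.

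The quantum torus $\Yim_t$ is the $R$-span of the monomials, with product $m*n=t^{\Lambda(m,n)}mn$. The form $\Lambda$ is defined by the inverse quantum Cartan matrix. We only need the relation
\begin{equation}\label{gvector}
g_{i,s}(m)=\Lambda(y_{i,s},m)=u_{i,s+d_i}(m)-u_{i,s-d_i}(m).
\end{equation}
The kernel of $S_{i,t}$ is the subalgebra generated by the $Y_{i,p}(1+y_{i,p+d_i})$ and the $Y_{j,p}^{\pm1}$ with $j\neq i$. The ring $\Kt$ is the intersection of these kernels. Its canonical $R$-basis $(L_t(m))$ is indexed by the dominant monomials. Each $L_t(m)$ is a finite bar-invariant sum $m+\sum_{v\neq0}c_v\,my^v$ with $c_v\in\ZZ[t^{\pm1}]$.

For integers $a\leq b$, let $M_{a,b}$ be the group generated by the $Y_{i,p}$ with $a\leq p\leq b$. Let $S_{a,b}$ be the set of $(i,s)\in J$ with $a\leq s-d_i$ and $s+d_i\leq b$. By \eqref{gvector} they form a datum, which we call a \emph{window}. It comes from the quantum seed with variables
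$$X_{i,p}=\prod_{j\geq0,\ p+2jd_i\leq b}Y_{i,p+2jd_i}\qquad((i,p)\in\hat I,\ a\leq p\leq b),$$
where $X_{i,p}$ is frozen when $p-2d_i<a$.

\begin{thm}\label{known}\
\begin{enumerate}
\item The structure constants of the $L_t(m)$ lie in $R_+$ \cite{VV}, \cite{FHOO1}.
\item Let $m\in M_{a,b}$ be dominant, with $g(m)\geq0$ or $g(m)\leq0$ on $S_{a,b}$. Then $L_t(m)|_{S_{a,b}}$ is a quantum cluster monomial \cite{HL2}, \cite{KKOP}, \cite{FHOO2}.
\item If $\Glie$ is not of type $F_4$ or $G_2$, then $L_t(m)$ specializes at $t=1$ to the $q$-character of the simple module $L(m)$ \cite{Nak}, \cite{FHOO1}, \cite{FQ}.
\end{enumerate}
\end{thm}

In (2), the restriction is the truncated $q,t$-character. The monomial $m$ is a product of Kirillov--Reshetikhin monomials which all reach the right end of the window, or which all reach its left end. Each of these two families is a cluster.

\section{Positive bases}

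In sections 3, 4 and 5 the datum is arbitrary.

\subsection{Definition}

Let $M^+$ be a submonoid of $M$, and put $F=\{f\in M^+\mid g(f)=0\}$. We assume that for each $m\in M$ there is $f\in F$ with $mf\in M^+$. This holds for $M^+=M$. It also holds for the dominant monomials of a window, where $F$ is generated by the frozen variables.

\begin{defi}\label{positive}
A \emph{positive basis} is a family of pointed series $P_m\in\T_m$ $(m\in M^+)$, with coefficients in $R$, such that:
\begin{enumerate}
\item[(P1)] each $P_m$ is bar-invariant;
\item[(P2)] $P_m*P_n=\sum_vc_v(m,n)P_{mny^v}$ with $c_v(m,n)\in R_+$, where the sum is over the $v\in\NN^S$ such that $mny^v\in M^+$;
\item[(P3)] $P_m=\vartheta_m$ whenever $g(m)\geq0$ or $g(m)\leq0$.
\end{enumerate}
\end{defi}

The sums in (P2) may be infinite. For a quantum seed, the case $g(m)\geq0$ of (P3) concerns the monomials of the initial cluster. If some cluster has $g$-vectors $-e_k$ $(k\in S)$, we call it the \emph{opposite cluster}, and the case $g(m)\leq0$ concerns its monomials. By theorem \ref{theta}, the family $(\vartheta_m)_{m\in M}$ is a positive basis.

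\subsection{Inverting the frozen monomials}

We say that a property holds for \emph{large} $f\in F$ if it holds on $f_0F$ for some $f_0\in F$. For $f\in F$ we have $\Lambda(y^v,f)=0$. So on each $\T_m$, left and right multiplication by $f$ agree, up to a power of $t$, with the commutative multiplication $P\mapsto fP$.

\begin{lem}\label{local}
Let $(P_m)_{m\in M^+}$ be a positive basis. There is a positive basis $(Q_m)_{m\in M}$ such that, for each $m\in M$ and $v\in\NN^S$, we have $P_{mf}\equiv_vQ_{mf}$ for large $f\in F$.
\end{lem}

\demo
First we show that the coefficients of $P_m$ lie in $R_+$. Given $v$, choose $h\in M^+$ with $g(h)\geq0$, such that $mhy^w\in M^+$ and $g(mhy^w)\geq0$ for all $w\leq v$. By (P3) and lemma \ref{basic} (2), the basis elements indexed by $h$ and by these $mhy^w$ are monomials. So (P2) gives $P_m*h\equiv_v\sum_wc_w(m,h)\,mhy^w$, which proves the claim.

For $m\in M^+$ and $f\in F$ we have $P_f=f$. By (P2), the difference $fP_m-P_{mf}$ is an $R_+$-combination of basis elements. Hence $f^{-1}P_{mf}\leq P_m$ coefficient by coefficient.

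Now let $m\in M$. Each coefficient of $f^{-1}P_{mf}$ is defined for large $f$, lies in $R_+$, and does not increase when $f$ is multiplied by an element of $F$. It is therefore constant for large $f$. Let $Q_m$ be the series of these limits. Then $Q_{mf}=fQ_m$, so $P_{mf}\equiv_vQ_{mf}$ for large $f$.

Property (P1) passes to the limit. So does (P3), since $\vartheta_{mf}=f\vartheta_m$. For (P2), fix $m,n,v$ and take $f$ large. Up to one power of $t$ we have
$$Q_m*Q_n\equiv_v f^{-2}(P_{mf}*P_{nf})\equiv_v\sum_wc_w(mf,nf)\,Q_{mny^w}.$$
So the coefficient of $Q_{mny^v}$ in $Q_m*Q_n$ lies in $R_+$.
\qed

\section{Asymptotics of a positive basis}

A monomial $m$ is \emph{$(v,N)$-deep} if $|u\cdot g(m)|\geq N$ for all non-zero $u\in\NN^S$ with $u\leq v$. We say that $m$ lies in a $v$-chamber $C$ if $g(m)\in C$.

\begin{thm}\label{asymptotic}
Let $(Q_m)_{m\in M}$ be a positive basis. For each $v\in\NN^S$ there is $N\geq1$ with the following property. If $m$ is $(v,N)$-deep and lies in the $v$-chamber of $\theta$, then
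$$Q_m^\theta\equiv_v m .$$
\end{thm}

We argue by induction on $\sum_kv_k$, the case $v=0$ being trivial. Fix $v\neq0$, and a number $N_0\geq1$ which works for all $w\leq v$ with $w\neq v$. Until the end of this section, \emph{chamber} means $v$-chamber and \emph{$N$-deep} means $(v,N)$-deep.

If $m$ is $N_0$-deep and lies in the chamber of $\theta$, the induction hypothesis gives
\begin{equation}\label{defa}
Q_m^\theta\equiv_v m+a(m)\,my^v .
\end{equation}
By lemma \ref{basic} (1), the coefficient $a(m)$ is a bar-invariant element of $R$ and does not depend on the choice of $\theta$. We must show that $a(m)=0$ when $m$ is deep enough.

\subsection{Preliminary lemmas}

\begin{lem}\label{ineq}
Let $m,n\in M$. Suppose that the monomials $mny^w$, $w\leq v$, are all $N_0$-deep and lie in the chamber of $\theta$. Then
$$a(mn)\leq t^{-\Lambda(m,n)}\,(Q_m^\theta*Q_n^\theta)_v .$$
\end{lem}

\demo
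By (P2) we have $Q_m^\theta*Q_n^\theta=\sum_wc_wQ^\theta_{mny^w}$, with $c_w\in R_+$ and $c_0=t^{\Lambda(m,n)}$. Take the coefficient of $mny^v$. By \eqref{defa}, only $w=0$ and $w=v$ contribute. So this coefficient is $t^{\Lambda(m,n)}a(mn)+c_v$.
\qed

\begin{lem}\label{sign}
There is $N_1\geq N_0$ such that $a(m)\leq0$ for every $N_1$-deep monomial $m$.
\end{lem}

\demo
Choose $k\in S$ with $v_k>0$, and $x\in M$ with $g(x)=e_k$. Put
$$\xi=(Q_x^\theta)_v,\qquad\eta=(Q_{x^{-1}}^\theta)_v .$$
These elements of $R$ depend only on the chamber of $\theta$. So their degrees in $t$ are bounded above by a constant $D\geq0$.

By (P3) and lemma \ref{basic} (2), we have $Q_x^\theta=\Theta_\theta^{-1}*x*\Theta_\theta$. By theorem \ref{theta} (1), every non-zero $w$ which occurs in this series satisfies $\theta\cdot w<0$. In the same way, take $\theta'$ in the negative orthant and put $W=\Theta_{\theta'}^{-1}*\Theta_\theta$. Then $Q_{x^{-1}}^\theta=W^{-1}*x^{-1}*W$, and every non-zero $w$ which occurs there satisfies $\theta\cdot w>0$. Thus
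\begin{equation}\label{support}
\xi\neq0\ \Rightarrow\ \theta\cdot v<0,\qquad \eta\neq0\ \Rightarrow\ \theta\cdot v>0 .
\end{equation}

Choose $N_1$ so large that, for every $N_1$-deep $m$, the monomials $my^w$ and $mxy^w$ with $w\leq v$ are $(N_0+D)$-deep and lie in the chamber of $m$. Take such an $m$, and $\theta$ in its chamber. Apply lemma \ref{ineq} to the pairs $(x,m)$ and $(mx,x^{-1})$. By \eqref{pairing} and \eqref{defa} we obtain
\begin{align*}
a(mx)&\leq t^{-v_k}a(m)+t^{\,v\cdot g(m)}\,\xi,\\
a(m)&\leq t^{-v_k}a(mx)+t^{-v\cdot g(mx)}\,\eta .
\end{align*}
By \eqref{support} and the choice of $N_1$, the last term of each line involves only negative powers of $t$. Write $a_j$ for the coefficient of $t^j$ in $a$. For every $j\geq0$ we get
$$a(m)_j\leq a(mx)_{j+v_k}\leq a(m)_{j+2v_k}.$$
Since $a(m)_j=0$ for $j$ large, iteration gives $a(m)_j\leq0$ for all $j\geq0$. By bar-invariance this holds for all $j$.
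\qed

\begin{lem}\label{spread}
Let $m$ be $N_1$-deep, lying in a chamber $C$, with $a(m)\neq0$. Let $C'$ be either $C$, or a chamber separated from $C$ by exactly one hyperplane, this hyperplane being different from $v^\perp$. Let $n_0\in M$ lie in $C'$. Then for all large $l\in\NN$, the monomial $mn_0^l$ is $N_1$-deep, lies in $C'$, and satisfies $a(mn_0^l)\neq0$.
\end{lem}

\demo
Put $n=n_0^l$. For $l$ large, $n$ and the $mny^w$ with $w\leq v$ are $N_1$-deep and lie in $C'$. Take $\theta\in C$ and $\theta'\in C'$, and put $W=\Theta_\theta^{-1}*\Theta_{\theta'}$. Then
$$Q_m^{\theta'}=W^{-1}*Q_m^\theta*W\equiv_v W^{-1}*\big(m+a(m)\,my^v\big)*W .$$
If $C'=C$, then $W\equiv_v1$. Otherwise let $u^\perp$ be the separating hyperplane, with $u\in\NN^S$ primitive. By theorem \ref{theta} (1), every $w\leq v$ which occurs in $W^{\pm1}$ is a multiple of $u$, whereas $v$ is not. In both cases $(Q_m^{\theta'})_v=a(m)$.

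On the other hand $Q_n^{\theta'}\equiv_vn+a(n)\,ny^v$. So lemma \ref{ineq}, evaluated at $t=1$, gives
$$a(mn)|_{t=1}\leq a(m)|_{t=1}+a(n)|_{t=1}.$$
By lemma \ref{sign}, the first term on the right is negative and the second is non-positive. Hence $a(mn)\neq0$.
\qed

\subsection{Proof of theorem \ref{asymptotic}}

We show that $N=N_1$ works. Suppose that $m$ is $N_1$-deep and $a(m)\neq0$.

Assume first that $v\cdot g(m)>0$. A generic segment from the chamber of $m$ to the positive orthant crosses the hyperplanes one at a time, and it does not meet $v^\perp$. We apply lemma \ref{spread} at each crossing. We then apply it once more, with $C'=C$ and $g(n_0)=(1,\dots,1)$. This produces an $N_1$-deep monomial $m'$ with $g(m')\geq0$ and $a(m')\neq0$. But (P3) and lemma \ref{basic} (2) give $Q_{m'}^\theta=m'$ for $\theta$ in the positive orthant. This is a contradiction.

If $v\cdot g(m)<0$, the same argument applies with the negative orthant.
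\qed

\section{Minimality of the theta functions}

\subsection{Stable structure constants}

\begin{thm}\label{stable}
Let $(P_m)_{m\in M^+}$ be a positive basis. Let $m\in M^+$ and $v\in\NN^S$, and let $h_0\in M$ lie in the $v$-chamber of $\theta$. Take $l\in\NN$ large, then $f\in F$ large, and put $h=h_0^lf$. Then
$$c_w(m,h)=t^{\Lambda(my^w,h)}\,(P_m^\theta)_w\qquad\text{for all }w\leq v.$$
In particular, the coefficients of $P_m^\theta$ lie in $R_+$ for every generic $\theta$.
\end{thm}

\demo
Let $(Q_n)$ be given by lemma \ref{local}, and $N$ by theorem \ref{asymptotic}. For $l$ large, the monomials $h_0^l$ and $mh_0^ly^w$ with $w\leq v$ are $(v,N)$-deep and lie in the $v$-chamber of $\theta$. This remains true after multiplication by $f$, since $g(f)=0$. For $f$ large we therefore have
$$P_h^\theta\equiv_vh,\qquad P^\theta_{mhy^w}\equiv_vmhy^w\quad(w\leq v).$$
Expanding (P2) at $\theta$ gives
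$$P_m^\theta*h\equiv_v\sum_wc_w(m,h)\,mhy^w .$$
The formula follows by comparing coefficients. Since $v$ is arbitrary, so does the last assertion.
\qed

Thus, in a given depth, the decomposition of $P_m*P_h$ for large $h$ depends only on the chamber of $h$, apart from explicit powers of $t$.

\subsection{Expansion in theta functions}

\begin{thm}\label{minimal}
Let $(P_m)_{m\in M^+}$ be a positive basis. Then
$$P_m=\vartheta_m+\sum_{v\neq0}a_v\,\vartheta_{my^v}\qquad\text{with }a_v\in R_+ .$$
For each $v$ there is $h\in M^+$ such that $c_v(m,h)=t^{\Lambda(my^v,h)}a_v$.

The theta functions are the only positive basis indexed by $M$ in which every positive basis expands with coefficients in $R_+$.
\end{thm}

\demo
Choose $\theta$ in a $v$-chamber whose closure contains $g(my^v)$. By lemma \ref{basic} (3) we have $a_v=(P_m^\theta)_v$. Theorem \ref{stable} gives the first two assertions.

If another positive basis had the last property, its transition matrix to the theta functions and the inverse matrix would both be unitriangular with entries in $R_+$. Such a matrix is the identity.
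\qed

\section{The kernel of the $t$-screening operators}

We return to the setting of section \ref{Kt}, with $\Glie$ of any type.

\subsection{Theta functions on $J$}

Let $m$ be a monomial in the $Y_{i,p}^{\pm1}$, and let $v\in\NN^J$ have finite support. By theorem \ref{theta} (2) and (4), the coefficient of $my^v$ in $\vartheta_m$ is the same in all windows which contain $m$ and the support of $v$. These coefficients define a formal series over $J$, still denoted by $\vartheta_m$.

\begin{lem}\label{dominant}
If $m$ is not dominant, then $\vartheta_m$ has infinitely many terms.
\end{lem}

\demo
We first prove the following claim. Suppose that $m'=my^w$ occurs in $\vartheta_m$, and that $k\in J$ satisfies $w_k=0$ and $g_k(m')=-n<0$. Then $m'y_k^n$ occurs in $\vartheta_m$.

Put $v=w+ne_k$ and work in a large window. Choose $\theta$ with $-1<\theta_k<0$ and with all other coordinates greater than $n$. The only $u\leq v$ with $\theta\cdot u<0$ are multiples of $e_k$. So $\Theta_\theta\equiv_v\EE(y_k)$, by theorem \ref{theta} (1) and (4). We have $g_k(m'y_k^j)=-n$ for all $j$. Hence \eqref{binomial} gives
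$$(\vartheta_m)_w=(\vartheta_m^\theta)_w,\qquad
(\vartheta_m)_v=\sum_{j=0}^n\begin{bmatrix}n\\j\end{bmatrix}_t(\vartheta_m^\theta)_{w+je_k}.$$
All terms lie in $R_+$, so $(\vartheta_m)_v\geq(\vartheta_m)_w\neq0$. This proves the claim.

Now choose $i$ such that some $u_{i,p}(m)$ is negative, and let $p$ be the smallest such index. Put $k=(i,p-d_i)$. By \eqref{gvector} we have $g_k(m)=-n$, where $n=u_{i,p-2d_i}(m)-u_{i,p}(m)>0$. So $m_1=my_k^n$ occurs in $\vartheta_m$. It satisfies
$$u_{i,p-2d_i}(m_1)=u_{i,p}(m)<0,\qquad u_{i,p'}(m_1)\geq0\quad\text{for }p'<p-2d_i .$$
We can therefore apply the claim to $m_1$ and $(i,p-3d_i)$, and continue indefinitely.
\qed

\subsection{Decomposition of the simple $q,t$-characters}

By a \emph{positive basis of $\Kt$} we mean an $R$-basis $P_m\in m+\sum_{m'<m}R\,m'$, indexed by the dominant monomials, whose restriction to every window satisfies definition \ref{positive}. By theorem \ref{known} (1), (2) and theorem \ref{theta} (3), the canonical basis $(L_t(m))$ is one.

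\begin{thm}\label{kernel}\
\begin{enumerate}
\item The series $\vartheta_m$ is a Laurent polynomial if and only if $m$ is dominant. These Laurent polynomials form a positive basis of $\Kt=\bigcap_i\operatorname{Ker}(S_{i,t})$.
\item Every positive basis of $\Kt$ expands in this basis with coefficients in $R_+$. In particular
$$L_t(m)=\vartheta_m+\sum_{m'<m,\ m'\text{ dominant}}a_{m,m'}(t)\,\vartheta_{m'},\qquad a_{m,m'}(t)\in\NN[t^{\pm1}].$$
\item For dominant $m'<m$ there is a dominant $h$ such that the coefficient of $L_t(m'h)$ in $L_t(m)*L_t(h)$ is $t^{\Lambda(m',h)}a_{m,m'}(t)$.
\end{enumerate}
\end{thm}

\demo
Let $(P_m)$ be a positive basis of $\Kt$, and expand formally $P_m=\sum_va_v\vartheta_{my^v}$. The coefficient $a_v$ can be computed in any window which contains $m$ and the support of $v$. So $a_v\in R_+$ by theorem \ref{minimal}.

The theta functions have coefficients in $R_+$, so there is no cancellation in this sum. Since $P_m$ is a Laurent polynomial, the sum is finite, and every theta function which occurs in it is a Laurent polynomial. By lemma \ref{dominant}, its index is dominant.

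Apply this to $P_m=L_t(m)$. Then $\vartheta_m$ is a Laurent polynomial for every dominant $m$. Moreover $L_t(m)-\vartheta_m$ is a finite combination of $\vartheta_{m'}$, where $m'$ is dominant of strictly smaller weight. By induction on the dominant weight, $\vartheta_m$ lies in $\Kt$, and the $\vartheta_m$ form a basis of $\Kt$. This basis is positive by theorem \ref{theta}. We have proved (1) and (2), except for the fact that $a_{m,m'}$ involves only integer powers of $t$. This holds because the same is true of $L_t(m)$ and of the theta functions.

Finally, (3) is the second assertion of theorem \ref{minimal}, applied in a large window.
\qed

In particular $L_t(m)\geq\vartheta_m$ coefficient by coefficient. Equality holds when $m$ is the only dominant monomial of $L_t(m)$. Theorem \ref{known} (3) now gives:

\begin{cor}\label{modules}
Let $\Glie$ be of type $A$, $B$, $C$, $D$ or $E$. For every dominant $m$ we have
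$$\chi_q(L(m))=\sum_{m'\leq m,\ m'\text{ dominant}}a_{m,m'}\,\vartheta_{m'}|_{t=1},$$
where $a_{m,m}=1$ and $a_{m,m'}\in\NN$. Moreover $a_{m,m'}$ is the Jordan--H\"older multiplicity $[L(m)\otimes L(h):L(m'h)]$, for a dominant $h$ which depends on $m$ and $m'$.
\end{cor}

In types $F_4$ and $G_2$, theorem \ref{kernel} is a statement on the canonical basis, and we make no claim on the modules themselves.

\section{Complements on dual canonical bases}

Theorem \ref{minimal} and theorem \ref{theta} (3) give the following statement.

\begin{cor}\label{cluster}
Consider a quantum seed with skew-symmetric exchange matrix and scalar symmetrizer, which has an opposite cluster. Let $(P_m)_{m\in M}$ be a bar-invariant pointed basis of the quantum cluster algebra, or of the upper one, with frozen variables inverted. Suppose that it has structure constants in $R_+$, and that it contains the monomials of the initial cluster and of the opposite cluster. Then each $P_m$ is an $R_+$-combination of quantum theta functions.
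\end{cor}

Let $w$ be an element of the Weyl group of a symmetric Kac--Moody algebra. The quantum unipotent coordinate ring $A_q(\mathfrak n(w))$ is a quantum cluster algebra \cite{GLS}. Invert its frozen variables and normalize its dual canonical basis by powers of $q^{1/2}$. This basis is then bar-invariant, pointed and indexed by $M$, and there is an opposite cluster \cite{Qin}, \cite{KK}. The basis has positive structure constants \cite{Lus} and contains the cluster monomials \cite{KKKO}. Hence:

\begin{cor}
In every symmetric Kac--Moody type, each element of the normalized dual canonical basis of $A_q(\mathfrak n(w))$ is a combination of quantum theta functions with coefficients in $\NN[q^{\pm1/2}]$.
\end{cor}

We end with two remarks on the hypotheses. Both halves of (P3) are needed. For instance, the family $P_m=m$ satisfies (P1), (P2) and the half with $g(m)\geq0$, but it is not positive in the theta functions as soon as $S\neq\emptyset$. Also, no Kazhdan--Lusztig triangularity is used in the proof of theorem \ref{minimal}, whereas the parameter $t$ and the bar involution are essential in lemma \ref{sign}. We do not know whether the theorem holds for positive bases at $t=1$ which have no positive quantization.

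\end{document}
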